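\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\eq}{{\mathrm{eq}}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Frac}{\operatorname{Frac}}
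\newcommand{\tr}{\operatorname{tr}}

\title{Toda lattice, shift operators and quantum cohomology of fixed loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Keywords:} affine Grassmannian, Toda lattice, quantum cohomology, Dubrovin's conjecture.}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
The equivariant homology of the affine Grassmannian, which Bezrukavnikov and Finkelberg identified with the quantized Toda lattice, acts on equivariant quantum cohomology by shift operators. We take logarithms of these operators. We deduce that for a smooth projective variety $X$ with a reductive group action, the equivariant big quantum connection is formally a pull-back of the non-equivariant one. It follows that at a generic point the quantum connection of $X$ is, up to exponential twists, the sum of those of the components of the fixed locus of a torus. In particular, if a torus acts on $X$ with isolated fixed points, then the ordinary big quantum cohomology of $X$ is generically semisimple and $X$ satisfies the Virasoro conjecture.
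\end{abstract}

\section{Introduction}

Let $G$ be a simply connected semisimple complex group, with Cartan subalgebra $\ft$, Weyl group $W$ and affine Grassmannian $\Gr$. Bezrukavnikov and Finkelberg~\cite{BF} computed the cohomology and the homology of $\Gr$, equivariantly for regular loops and loop rotation. The cohomology is the ring of functions on the deformation to the normal cone of the diagonal in $(\ft/W)^2$. The homology is the quantized Toda lattice of the dual group. They pointed out that the same integrable system governs the quantum cohomology of $G/B$, see~\cite{GK,Kim}. The reason is now understood: the homology of $\Gr$ acts on the equivariant quantum connection of a smooth projective $G$-variety, and the loop rotation parameter becomes the variable $z$ of that connection~\cite{T2,GMP,CCL}. For a torus this is the action of difference operators on $\ft$ by {\em shift operators}.

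The deformation to the normal cone of the diagonal is the groupoid that governs $z$-connections on $\ft/W$. So the two computations of~\cite{BF}, read together, suggest that the equivariant quantum connection should extend to the directions of the equivariant parameters. We prove this, and we use it to describe {\em non-equivariant} quantum cohomology.

Let a torus $T$ act on a smooth projective variety $X$. By the Bia\l{}ynicki-Birula decomposition, the cohomology of $X$ is the sum of the cohomologies of the components of $X^T$. Localization gives a similar splitting of equivariant quantum cohomology, but only after the equivariant parameters are inverted. If $X^T$ is finite, the equivariant quantum cohomology is therefore generically semisimple for a trivial reason, and this says nothing directly about the non-equivariant limit. Generic semisimplicity in that limit is the subject of Dubrovin's conjecture~\cite{Du}, and it is the hypothesis under which Givental and Teleman~\cite{Gi1,T1} reconstruct all genera from genus zero. It has been established class by class: for $G/B$ in~\cite{Ko}, for toric varieties in~\cite{I1}, for (co)minuscule varieties in~\cite{CMP}, and for coadjoint varieties in~\cite{GMS,PS}. It passes to projective bundles, and to blowups along centers that have the same property~\cite{Ba,IK,I4}.

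We show that nothing is lost in the non-equivariant limit. A formal change of the equivariant parameters can be undone by a change of the big quantum parameter (Theorem~\ref{main}). Consequently the big quantum cohomology of $X$ at a generic point is the product of those of the components of $X^T$ (Theorem~\ref{BB}). In particular it is generically semisimple whenever $X^T$ is finite (Theorem~\ref{ss}). This covers all smooth projective spherical varieties and, by deformation, the Hilbert schemes of points on all rational surfaces.

The argument is as follows. On the formal neighborhood of a point with nonzero Novikov variables, a shift operator is an automorphism of an inverse limit of finite dimensional vector spaces. It therefore has a Jordan decomposition, and the logarithm of its unipotent part is the missing covariant derivative. Its polar part is a quantum multiplication. Since every even quantum multiplication is already the polar part of a derivative along the big parameter, the new direction is redundant. Only the shift operators of a maximal torus are needed for this; the full Toda algebra serves as motivation.

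{\bf Sources and closest work.}
Shift operators go back to Seidel~\cite{Se} and to~\cite{BMO}; we use Iritani's version for big quantum cohomology~\cite{I2}. For toric varieties Iritani~\cite{I3} already used them to move the big parameter. The view of equivariant quantum cohomology as a Lagrangian in the Toda phase space is Teleman's~\cite{T2}. Lemma~\ref{pull} is a standard argument from the theory of unfoldings~\cite{HM}. Section~\ref{rank1} follows the method of~\cite{Br,IK,I4}, and Theorem~\ref{BB} is modeled on the decompositions in~\cite{IK,I4}. For flag varieties, Hinault, Li, Yu, Zhang and Zhang~\cite{HLYZZ} extended Chow's mirror theorem~\cite{Ch} to big quantum cohomology. We expect that Theorem~\ref{flag} and the flag case of Corollary~\ref{examples} can also be extracted from their work, and we claim no priority for those cases. To our knowledge Theorems~\ref{main}, \ref{BB} and~\ref{ss} are new. We do not construct exceptional collections, and we prove nothing about the Stokes matrices in Dubrovin's conjecture.

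\section{Notation and statements of the results}

\subsection{Notation}
All varieties are smooth, projective and connected, over $\C$. We write $H(X)=H^\bullet(X,\C)$, and $H^\ev(X)$ for its even part. Fix nef line bundles $\omega_1,\dots,\omega_m$ on $X$ with ample product, and put $q^d=\prod_jq_j^{\omega_j\cdot d}$ for a curve class $d$. On a subvariety we use the restrictions of the $\omega_j$.

Let $\phi_1=1,\phi_2,\dots,\phi_n$ be a homogeneous basis of $H^\ev(X)$. Put $\tau=\sum\tau^i\phi_i$ and $\pa_i=\pa/\pa\tau^i$. The big quantum product on $H(X)\otimes\C[[q,\tau]]$ is defined by
$$(\alpha\star\beta,\gamma)=\sum_{d,r}\frac{q^d}{r!}\langle\alpha,\beta,\gamma,\tau,\dots,\tau\rangle_{0,r+3,d}.$$
The {\em quantum connection} $\cQ(X)$ is the flat connection
\begin{equation}\label{conn}
\nabla_i=\pa_i+z^{-1}\phi_i\star,\qquad \nabla_{z\pa_z}=z\pa_z-z^{-1}E\star+\mu .
\end{equation}
Here $E=c_1(X)+\sum(1-\frac12\deg\phi_i)\tau^i\phi_i$ and $\mu=\frac12(\deg-\dim X)$.

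\subsection{Points and germs}\label{points}
Let $\Omega\supset\C$ be an algebraically closed field. If $\cO$ is a $\C$-algebra with commuting derivations $\pa_1,\dots,\pa_r$, then a homomorphism $\beta:\cO\to\Omega$ defines the Taylor homomorphism
$$T_\beta:\ \cO\to\Omega[[t^1,\dots,t^r]],\qquad f\mapsto\sum_a\beta(\pa^af)\,t^a/a!\,.$$
It carries $\pa_i$ to $\pa/\pa t^i$, which we also denote by $\pa_i$.

By the divisor and dimension axioms, the coefficient of a monomial in $q$ in a structure constant of $\star$ is a polynomial in the $\tau^i$ and the exponentials $e^{\tau\cdot d}$. So the structure constants can be expanded in $\C[[q,\tau-c]]$ for any $c\in H^\ev(X)$. A {\em point} for $X$ is a $\C$-algebra homomorphism $b:\C[[q,\tau-c]]\to\Omega$. It is {\em generic} if it is injective.

Applying $b$ to the structure constants gives an algebra $QH_b(X)=(H^\ev(X)\otimes\Omega,\star)$. Applying $T_b$ to~\eqref{conn} gives the {\em germ} $\cQ_b(X)=H(X)\otimes\Omega[[t,z]]$. The germ determines the algebra: $QH_b(X)$ is the span of the operators $z\nabla_i$ on the fiber at $t=z=0$.

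Let $\Delta_X$ be the determinant of the matrix $\tr(\phi_i\star\phi_j\star\,|\,H^\ev(X))$. The quantum cohomology of $X$ is {\em generically semisimple} if $\Delta_X\ne0$. Equivalently, $QH_b(X)$ is semisimple for one, or every, generic $b$. The exponentials $e^{\tau\cdot d}$ separate curve classes modulo torsion, so this condition does not depend on the $\omega_j$. It is invariant under deformations of $X$ in smooth projective families.

\subsection{Equivariant parameters}
From now on $G$ is any connected reductive group acting on $X$, and $T$ is a maximal torus. Let $\la=(\la_1,\dots,\la_r)$ be linear coordinates on $\ft$, and put $\la\pa_\la=\sum\la_j\pa/\pa\la_j$. Lift a homogeneous basis of $H(X)$ containing the $\phi_i$ to homogeneous classes in $H^\bullet_G(X)$. This identifies $H_T^\bullet(X)$ with $H(X)\otimes\C[\la]$, and $W$ acts only on the second factor.

The equivariant quantum product at $\tau=\sum\tau^i\phi_i$ has $W$-invariant structure constants in
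$$R=\C[\la][[q,\tau]],$$
and it reduces to the ordinary product at $\la=0$. It defines commuting operators
$$\nabla_i=\pa_i+z^{-1}\phi_i\star,\qquad\nabla^\eq=z\pa_z+\la\pa_\la-z^{-1}E\star+\mu,$$
where $E$ now involves the equivariant class $c_1^T(X)$. For a point $b:\C[[q,\tau]]\to\Omega$ we expand in powers of $\la$ and apply $T_b$. We obtain the same operators on
$$\cQ_b^G(X)=H(X)\otimes\Omega[[t,\la,z]]^W.$$

\begin{thm}\label{main}
Assume that $b(q_j)\ne0$ for all $j$. There is a retraction
$$\pi:\ \Spf\Omega[[t,\la]]^W\to\Spf\Omega[[t]]$$
onto the locus $\la=0$, and a parity preserving isomorphism $\cQ^G_b(X)\cong\pi^*\cQ_b(X)$, equal to the identity at $\la=0$, which carries $\nabla_i$ to $\nabla_{\pa_i}$ and $\nabla^\eq$ to $\nabla_{z\pa_z}+\nabla_{\la\pa_\la}$.

In particular, the even equivariant quantum cohomology algebra over $\Omega[[t,\la]]^W$ is the pull-back by $\pi$ of the even non-equivariant one.
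\end{thm}

\subsection{Fixed loci}
Let a torus $T$ act on $X$, and let $F$ run over the connected components of $X^T$.

\begin{thm}\label{BB}
There are a field $\Omega$, a generic point $b$ for $X$, and generic points $b_F$ for the $F$, all with values in $\Omega$, such that the following holds.

a) There is an isomorphism of $\Omega$-algebras $QH_b(X)\cong\prod_FQH_{b_F}(F)$.

b) There are an isomorphism $(\vartheta_F):\Spf\Omega[[t]]\to\prod_F\Spf\Omega[[t_F]]$ and a parity preserving isomorphism
$$\cQ_b(X)\cong\bigoplus_F\vartheta_F^*\cQ_{b_F}(F)$$
compatible with the operators $\nabla_i$. Moreover, $\cQ_b(X)$ is a direct sum of subconnections, on each of which the two operators $\nabla_{z\pa_z}$ differ by a constant multiple of $z^{-1}$.
\end{thm}

\subsection{Semisimplicity}

\begin{thm}\label{ss}
a) If a torus acts on $X$ with finitely many fixed points, then the quantum cohomology of $X$ is generically semisimple.

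b) For any action of a torus $T$, the quantum cohomology of $X$ is generically semisimple if and only if this holds for every component of $X^T$.
\end{thm}

Part a) depends only on Theorem~\ref{main}. Its proof uses neither~\ref{change} nor Section~\ref{rank1}.

\begin{cor}\label{examples}
The quantum cohomology of $X$ is generically semisimple, and the Virasoro conjecture holds for $X$ in all genera, in each of the following cases:

a) $X$ has a torus action with finitely many fixed points; for example, $X$ is a flag variety $G/P$, a smooth $T$-stable subvariety of one, or a smooth projective spherical variety;

b) $X$ is a Hilbert scheme of points on a rational surface.
\end{cor}

\subsection{Flag varieties}
For $X=G/P$ we take the $\omega_j$ to be the generators of the nef cone. The structure constants then lie in $\C[q][[\tau]]$. The small quantum cohomology of $G/P$ need not be reduced, but the big one is as nonsingular as possible. For coadjoint varieties this was proved in~\cite{PS}.

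\begin{thm}\label{flag}
For every $q\in(\C^\times)^m$ the ring $(H(G/P)\otimes\C[[\tau]],\star)$ is regular.
\end{thm}

\section{Geometry}

\subsection{The fundamental solution}
Let $T$ act on $X$. Define an operator $M$ on equivariant cohomology by
$$(M\alpha,\beta)=(\alpha,\beta)+\sum_{(d,r)\ne(0,0)}\frac{q^d}{r!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\beta}{z-\psi}\Big\rangle^T_{0,r+2,d}.$$
By virtual localization~\cite{GP}, it is an element of $\End H(X)\otimes\C(\la,z)[[q,\tau]]$, and its denominators are products of linear forms. It equals $e^{\tau/z}$ at $q=0$, so it is invertible. Put
$$\delta=z\pa_z+\la\pa_\la+\tfrac12\deg,\qquad\cG=\delta-\tfrac12\dim X-z^{-1}c_1^T(X).$$
We use the standard identities
\begin{equation}\label{fund}
\pa_i\circ M=M\circ\nabla_i,\qquad\cG\circ M=M\circ\nabla^\eq.
\end{equation}
The first is the topological recursion relation. For the second, note that $M$ is homogeneous of degree zero when $z,\la,\tau^i,q^d$ have degrees $1,\ 1,\ 1-\frac12\deg\phi_i,\ c_1\cdot d$. By the divisor equation, multiplying the term of class $d$ in $M$ by $c_1\cdot d$ gives $z^{-1}(M\circ(c_1^T\star)-c_1^TM)$. Substituting this and the first identity into Euler's equation gives the second.

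For a variety $F$ with the trivial torus we write $M_F(\sigma)$ for this operator at the parameter $\sigma\in H^\ev(F)$.

\subsection{Shift operators}
For a cocharacter $k$ of $T$, let $\pa_k$ be the corresponding constant vector field on $\ft$. By localization, $H(X)\otimes\C(\la,z)=\bigoplus_FH(F)\otimes\C(\la,z)$. Define an operator $\cS_k$ preserving this decomposition by
\begin{equation}\label{shift}
\cS_k|_F=q^{d_F(k)}\prod_x\frac{\prod_{c\le0}(x+cz)}{\prod_{c\le-\chi(k)}(x+cz)}\circ e^{-z\pa_k}.
\end{equation}
Here $x=\rho+\chi$ runs over the equivariant Chern roots of the normal bundle $N_F$, with $\rho$ an ordinary Chern root and $\chi$ a weight of $T$. The effective class $d_F(k)$ is defined by the $X$-bundle over $\mathbb P^1$ attached to $k$: it is the class of the section given by a point of $F$, minus the minimal section class.

The next result is due to Iritani; see~\cite[\S3]{I2}, in particular Theorem~3.14 and Corollary~3.15 there, and also~\cite[\S2]{I4}. The operator $\bS_k$ counts sections of the bundle just mentioned. Its coefficients are polynomial in $\la$ and $z$ because $X$ is projective.

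\begin{prop}\label{iritani}
For each $k$ there is a parity preserving operator $\bS_k=S_k\circ e^{-z\pa_k}$, with $S_k\in\End H(X)\otimes\C[\la,z][[q,\tau]]$, such that:

a) $M\circ\bS_k=\cS_k\circ M$;

b) $\bS_0=1$, and $\bS_k\bS_l=\bS_l\bS_k$ is a monomial in $q$ times $\bS_{k+l}$;

c) $S_k|_{z=0}$ is quantum multiplication by an even class, the Seidel element.
\end{prop}

\begin{lem}\label{commute}
The operator $\bS_k$ commutes with $\nabla_i$ and $\nabla^\eq$. If $T$ is a maximal torus of a group $G$ acting on $X$, then $w\bS_kw^{-1}=\bS_{wk}$ for $w\in W$.
\end{lem}

\begin{proof}
By~\eqref{fund} it suffices to show that $\cS_k$ commutes with $\pa_i$ and $\cG$. The first is clear. Put $a=\sum_x\chi(k)$. The product in~\eqref{shift} is homogeneous of degree $a$, so $[\delta,\cS_k]=a\cS_k$ on the summand of $F$. Since $c_1^T(X)|_F=c_1(F)+\sum x$, we also have $[z^{-1}c_1^T(X),\cS_k]=a\cS_k$ there. Hence $[\cG,\cS_k]=0$.

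The group $W$ commutes with $M$ because $\tau$ is $W$-invariant. Formula~\eqref{shift} is natural under the normalizer of $T$, so $w\cS_kw^{-1}=\cS_{wk}$.
\end{proof}

\section{Algebra}

\subsection{Logarithm of a difference operator}\label{logs}
Let $\Bbbk$ be an algebraically closed field of characteristic zero, and let $\cO$ be a ring of formal power series over $\Bbbk$ in finitely many variables. Let $\fm$ be the maximal ideal of $\cO[[z]]$, and let $\cM$ be a free $\cO[[z]]$-module of finite rank.

By an {\em operator} on $\cM$ we mean a $\Bbbk$-linear endomorphism preserving every $\fm^s\cM$. We call it semisimple, or nilpotent, if it is so on each of the finite dimensional spaces $\cM/\fm^s\cM$. The Jordan decompositions on these spaces are compatible. So an invertible operator $\bS$ can be written uniquely as
$$\bS=U\exp(L),$$
with $U$ semisimple, $L$ nilpotent and $[U,L]=0$. We write $L=\log_u\bS$.

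An operator commuting with $\bS$ commutes with $U$ and $L$. The map $\log_u$ is additive on commuting operators and vanishes on scalars. These facts are checked on each $\cM/\fm^s\cM$.

\begin{lem}\label{log}
Let $\pa$ be a constant vector field on $\Spf\cO$. Suppose that $\bS$ is invertible and $\bS f=e^{-z\pa}(f)\,\bS$ for all $f\in\cO[[z]]$. Then $U$ is $\cO[[z]]$-linear, and $[L,f]=-z\pa(f)$. Moreover $\cM$ is the direct sum of finitely many eigenspaces of $U$, and these are free submodules.
\end{lem}

\begin{proof}
The derivation $z\pa$ preserves $\fm^s$ and is nilpotent on $\cO[[z]]/\fm^s$. The multiplication map
$$\cO[[z]]/\fm^s\otimes_\Bbbk\cM/\fm^s\cM\to\cM/\fm^s\cM$$
intertwines $e^{-z\pa}\otimes\bS$ with $\bS$. It therefore intertwines the semisimple parts, $1\otimes U$ and $U$. It also intertwines the logarithms of the unipotent parts, $-z\pa\otimes1+1\otimes L$ and $L$. This proves the first two claims. Since $U$ is linear, its eigenvalues on $\cM/\fm^s\cM$ are its eigenvalues on $\cM/\fm\cM$. The last claim follows.
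\end{proof}

\subsection{Redundant directions}
Let $\cO=\Bbbk[[t^1,\dots,t^n,\la_1,\dots,\la_r]]$. Suppose that $\cM[z^{-1}]$ carries a flat connection such that $z\nabla_{z\pa_z}$, and $z\nabla_\xi$ for all vector fields $\xi$ on $\Spf\cO$, preserve $\cM$. Let $A_\xi$ be the $\cO$-linear endomorphism of $\cM/z\cM$ induced by $z\nabla_\xi$.

\begin{lem}\label{pull}
Suppose that the $A_{\pa/\pa t^i}$ are linearly independent over $\cO$, and that their $\cO$-span contains the $A_{\pa/\pa\la_j}$. Then there is a unique pair consisting of a retraction $\pi:\Spf\cO\to\Spf\Bbbk[[t]]$ and an isomorphism of connections $\cM\cong\pi^*(\cM|_{\la=0})$ which is the identity at $\la=0$.
\end{lem}

\begin{proof}
Write $A_{\pa/\pa\la_j}=\sum_ic_j^iA_{\pa/\pa t^i}$, and put $V_j=\pa/\pa\la_j-\sum_ic^i_j\,\pa/\pa t^i$. Then $A_{V_j}=0$, so $\nabla_{V_j}$ preserves $\cM$. By flatness so does $\nabla_{[V_j,V_l]}$, that is, $A_{[V_j,V_l]}=0$. But $[V_j,V_l]$ is a combination of the $\pa/\pa t^i$. Hence it vanishes.

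There are therefore unique functions $\tilde t^i\in\cO$ which are killed by all $V_j$ and restrict to $t^i$ at $\la=0$. They define $\pi$. In the coordinates $(\tilde t,\la)$ we have $V_j=\pa/\pa\la_j$. A basis of $\cM|_{\la=0}$ extends uniquely to a basis of $\cM$ killed by the commuting operators $\nabla_{V_j}$. By flatness, the remaining connection matrices in this basis do not depend on $\la$. This proves existence.

For any pair as in the lemma, a vector field $\xi$ tangent to the fibers of $\pi$ has $A_\xi=0$. So these fields are spanned by the $V_j$, and the pair is the one constructed above.
\end{proof}

\subsection{Change of base point}\label{change}
The logarithm $\log_u$ depends on the base point, and we need to know how.

Let $\cO$ be a power series ring over $\Bbbk\supset\C$. Let $\pa_1,\dots,\pa_n,\pa_\la$ be the partial derivatives in $n+1$ of its variables, and denote the other variables, if there are any, by $q$. Suppose that
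$$\cM=\bigoplus_a\cM_a,\qquad\bS=\bigoplus_au_a\exp(L).$$
Here each $u_a$ is a nonzero constant times a monomial in $q$, and $L$ is a nilpotent operator which preserves the submodules $\cM_a$ and satisfies $[L,f]=-z\pa_\la(f)$. In a basis we have $L=-z\pa_\la+C$ and $\bS=S\circ e^{-z\pa_\la}$, with matrices $C,S$ over $\cO[[z]]$.

Let $\beta:\cO\to\Omega$ be injective. Apply $T_\beta:\cO\to\Omega[[t,\ell]]$ to $C$ and $S$, where $\ell$ is the Taylor variable of $\pa_\la$. We obtain commuting operators $L_\beta$ and $\bS_\beta$ on a free $\Omega[[t,\ell,z]]$-module $\cM_\beta$.

\begin{lem}\label{reexp}
The operator $\bS_\beta$ is invertible. On each eigenspace of its semisimple part, $L_\beta-\log_u\bS_\beta$ is a scalar in $\Omega$.
\end{lem}

\begin{proof}
The homomorphism $T_\beta$ is the composition of the Taylor map $\cO\to\cO[[t,\ell]]$ with $\beta$. Let $V$ be the base change of $\cM$ along the Taylor map, taken modulo $(t,\ell,z)^s$. It is a free $\cO$-module of finite rank, on which $L$ and $\bS$ act $\cO$-linearly. Its base change along $\beta$ is $\cM_\beta/(t,\ell,z)^s\cM_\beta$.

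The Taylor map $\cM\to V$ is continuous, commutes with $L$ and $\bS$, and has image generating $V$ over $\cO$. Modulo the maximal ideal of $\cO$, the module $V$ is a quotient of $\cM/\fm^s\cM$, so $L$ is nilpotent there. Hence $\exp(L)$ converges on $V$, and the identity $\bS=\bigoplus u_a\exp(L)$ holds on $V=\bigoplus V_a$.

Let $\cO'\subset\Omega$ be obtained from $\cO$ by adjoining the eigenvalues of $L$ on $V$. It is a domain finite over $\cO$, hence a complete local ring. The eigenvalues lie in its maximal ideal. For an eigenvalue $e$, consider the kernel of a high power of $L-e$ in $V_a\otimes_\cO\cO'$. On this kernel
$$\bS=u_a\exp(e)\cdot\exp(L-e).$$
These kernels span $V\otimes_\cO\Omega$. So on each of them $\bS_\beta$ has the single eigenvalue $u_a\exp(e)\ne0$, and $\log_u\bS_\beta=L_\beta-e$.

It remains to see that $u_a\exp(e)$ determines $e$. If $u_a\exp(e)=u_{a'}\exp(e')$, then $u_a/u_{a'}$ is a unit of $\cO'$ congruent to $1$. It is also a constant times a Laurent monomial in $q$. As $\cO$ is normal, it equals $1$. Then $\exp(e-e')=1$, and $e=e'$.
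\end{proof}

\section{Rank 1}\label{rank1}

In this section $T=\Gm$ and $\bS=\bS_1$. We describe the equivariant quantum connection, together with $\bS$, near $q=\tau=0$, $\la=1$. Put
$$\cO_1=\C[[q,\tau,\la-1]],\qquad\cK=\C[[\la-1]]((z))[[q,\tau]].$$
Laurent expansion at $z=0$ makes $M$ a matrix over $\cK$. This expansion commutes with $e^{-z\pa_\la}$ and with the derivations. We write $\iota_F$ for the embedding of a fixed component $F$.

\subsection{Stirling's series}
Write the Chern roots of $N_F$ as $x=\rho+\nu\la$, with nonzero integers $\nu$, and put $\nu_F=\sum_x\nu$. Choose logarithms of these integers. Then $\log x=\log\nu+\log(\la+\rho/\nu)$ is a power series in $\la-1$ and $\rho$. Let
$$g(x)=\frac{x\log x-x}{z}+\frac12\log x+\sum_{j\ge2}\frac{B_j}{j(j-1)}\Big(\frac zx\Big)^{j-1},$$
where the $B_j$ are the Bernoulli numbers. This series satisfies
\begin{equation}\label{stirling}
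g(x)-g(x-z)=\log x,\qquad\delta g(x)=x/z+1/2.
\end{equation}
The component of $\sum_x(x\log x-x)$ in $H^0(F)$ is $h_F+\la\sum_x\nu\log\nu$, where
$$h_F=\nu_F\la(\log\la-1).$$
We remove it, and put
$$\gamma_F=\sum_xg(x)-z^{-1}\Big(h_F+\la\sum_x\nu\log\nu\Big).$$
The coefficient of $z^{-1}$ in $\gamma_F$ is nilpotent, so $e^{\pm\gamma_F}\in H(F)\otimes\cK$.

Put $D_F=-z\pa_\la+h_F'$ and $u_F=q^{d_F(1)}\prod_x\nu^\nu$. Since $h'_F=\nu_F\log\la$ vanishes at $\la=1$, the series $\exp(D_F)$ converges $(\la-1,z)$-adically on the coefficient of each monomial in $q,\tau$. Its sum is
$$\exp(D_F)=\exp\Big(\frac{h_F(\la)-h_F(\la-z)}z\Big)\circ e^{-z\pa_\la}.$$
Now~\eqref{shift}, \eqref{stirling} and the identity $\la h_F'-h_F=\nu_F\la$ give
\begin{align}
e^{-\gamma_F}\circ\cS_1|_F\circ e^{\gamma_F}&=u_F\exp(D_F),\label{conjS}\\
e^{-\gamma_F}\circ\cG|_F\circ e^{\gamma_F}&=\delta-\tfrac12\dim F-z^{-1}c_1(F)-z^{-1}\nu_F\la.\label{conjG}
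\end{align}

\subsection{Localization}
We recall three known facts about Givental's Lagrangian cones. We choose the sign of $z$ so that the $J$-function $J=zM(1)$ lies on the cone. Let $\cL_F$ be the cone of $F$. Let $\cL_F^{\rm tw}$ be the cone of the theory twisted by $N_F$ and the inverse equivariant Euler class.

\begin{enumerate}
\item The Laurent expansion of $\iota_F^*J$ at $z=0$ lies on $\cL_F^{\rm tw}$. See~\cite{Br}, \cite[\S3]{FL} and~\cite[\S4]{I4}.
\item Multiplication by $e^{-\gamma_F}$ carries $\cL_F^{\rm tw}$ to $\cL_F$. This is the quantum Riemann--Roch theorem~\cite{CG}. The scalar factor that we removed preserves $\cL_F$ by the string equation.
\item The tangent space to $\cL_F$ at any point has the form $M_F(\sigma)H(F)[[z]]$ for some $\sigma$. See~\cite{Gi2,CG}.
\end{enumerate}

Fact (1) needs no assumption on the one-dimensional orbits, for the following reason. In the localization formula for $\iota_F^*J$, consider the fixed loci where the marked point carrying $\psi$ lies on a component covering an orbit closure. There $\psi$ has nonzero weight, so the contribution is regular at $z=0$. Add $\iota_F^*\tau$ to the sum of these contributions, and call the result $\mathbf t(z)$. On the other fixed loci the marked point lies on a maximal connected subcurve mapped to $F$. Each further marked point or attached branch on this subcurve contributes a term of $\mathbf t(-\psi)$ to a twisted descendant invariant of $F$. The total is the point of $\cL_F^{\rm tw}$ with regular part $z+\mathbf t(z)$.

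\begin{lem}\label{birk}
There are $\sigma_F\in H^\ev(F)\otimes\cO_1$ and parity preserving $\Psi_F\in\Hom(H(X),H(F))\otimes\cO_1[[z]]$ such that
\begin{equation}\label{factor}
e^{-\gamma_F}\circ\iota_F^*\circ M=M_F(\sigma_F)\circ\Psi_F.
\end{equation}
At $q=0$ we have $\sigma_F=\sigma_F^0+\iota_F^*\tau$, with $\sigma_F^0\in H^{>0}(F)[[\la-1]]$. The map $\bigoplus_F\Psi_F$ is invertible.
\end{lem}

\begin{proof}
By (1) and (2), $e^{-\gamma_F}\iota_F^*J$ is a family of points of $\cL_F$. The derivative of $J$ in the direction of a basis class $\phi$ is $M\phi$. (For odd $\phi$, introduce an odd parameter, differentiate, and set it to zero.) So the vectors $e^{-\gamma_F}\iota_F^*M\phi$ all lie in the same tangent space, and (3) gives~\eqref{factor}.

Write $-\gamma_F=\sigma_F^0/z+\gamma_F^+$ with $\gamma^+_F$ regular at $z=0$. At $q=0$ the identity~\eqref{factor} reads
$$e^{(\sigma^0_F+\iota_F^*\tau)/z}\,e^{\gamma_F^+}\iota_F^*=e^{\sigma_F/z}\,\Psi_F.$$
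Apply both sides to $1$. Since $\Psi_F(1)$ is regular at $z=0$, we get $\sigma_F=\sigma_F^0+\iota_F^*\tau$. Then $\Psi_F=e^{\gamma_F^+}\iota_F^*$ at $q=0$. Finally $\bigoplus\iota_F^*$ is invertible at $\la=1$, by the localization theorem.
\end{proof}

\subsection{Splitting of the equivariant connection}
Put $p_F=\sigma_F-h_F\cdot1$, and let $c_F\in H^\ev(F)$ be its constant term. By Lemma~\ref{birk}, the functions $q$, $\la-1$ and the components of all the $p_F-c_F$ form a coordinate system on $\Spf\cO_1$. We use $p_F$ to pull back $\cQ(F)$, in the directions of $\tau$, $\la$ and $z$.

\begin{prop}\label{split}
The isomorphism $\bigoplus\Psi_F:H(X)\otimes\cO_1[[z]]\to\bigoplus_Fp_F^*\cQ(F)$ carries
$$\nabla_i\ \text{ to }\ \nabla_{\pa_i},\qquad\nabla^\eq\ \text{ to }\ \nabla_{z\pa_z}+\la\nabla_{\pa_\la},\qquad\bS\ \text{ to }\ \bigoplus_Fu_F\exp(-z\nabla_{\pa_\la}).$$
The operator $z\nabla_{\pa_\la}$ is nilpotent in the sense of~\ref{logs}.
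\end{prop}

\begin{proof}
Write $\nabla'$ for the pull-back of $\cQ(F)$ by $\sigma_F$. By~\eqref{fund} for $F$, the operator $M_F(\sigma_F)$ carries $\nabla'_{\pa_i}$ and $\nabla'_{\pa_\la}$ to $\pa_i$ and $\pa_\la$. It carries $\nabla'_{z\pa_z}+\la\nabla'_{\pa_\la}$ to $\delta-\frac12\dim F-z^{-1}c_1(F)$.

Adding a multiple of $1$ to the parameter does not change the quantum product, and it adds the same multiple of $1$ to $E$. Therefore
$$\nabla_{\pa_i}=\nabla'_{\pa_i},\qquad\nabla_{\pa_\la}=\nabla'_{\pa_\la}-z^{-1}h_F',\qquad\nabla_{z\pa_z}=\nabla'_{z\pa_z}+z^{-1}h_F.$$
So $M_F(\sigma_F)$ carries $\nabla_{z\pa_z}+\la\nabla_{\pa_\la}$ to the right side of~\eqref{conjG}, and it carries $-z\nabla_{\pa_\la}$ to $D_F$. The claims about $\nabla_i$ and $\nabla^\eq$ now follow from~\eqref{fund}, \eqref{conjG} and~\eqref{factor}.

On the associated graded of the $\fm$-adic filtration, $z\nabla_{\pa_\la}$ acts as $z\pa_\la$ plus cup product with the constant term of $\pa_\la p_F$. This constant term lies in $H^{>0}(F)$, by Lemma~\ref{birk} and because $h_F'(1)=0$. Hence $z\nabla_{\pa_\la}$ is nilpotent.

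At each order in $q$ and $\tau$ the operator $M_F(\sigma_F)$ has a pole of finite order in $z$, so it is continuous. It thus carries $\exp(-z\nabla_{\pa_\la})$ to $\exp(D_F)$. The claim about $\bS$ follows from Proposition~\ref{iritani}a), \eqref{conjS} and~\eqref{factor}.
\end{proof}

\section{Geometry vs Algebra}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
Let $\cM=H(X)\otimes\Omega[[t,\la,z]]$. Expand the $S_k$ in powers of $\la$ and $z$, and apply $T_b$. Then $\bS_k$, $z\nabla_i$ and $z\nabla^\eq$ are operators on $\cM$ in the sense of~\ref{logs}. Since $b(q_j)\ne0$, Proposition~\ref{iritani}b) shows that the $\bS_k$ are invertible.

Put $L_k=\log_u\bS_k$. These operators commute with each other and are additive in $k$. By Lemma~\ref{commute} they commute with $z\nabla_i$ and $z\nabla^\eq$. By Lemma~\ref{log} they satisfy $[L_k,f]=-z\pa_k(f)$; in particular they commute with $z$. Define
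$$\nabla_{\pa_k}=-z^{-1}L_k,\qquad\nabla_{z\pa_z}=\nabla^\eq-\nabla_{\la\pa_\la},$$
extending the first formula linearly to all vector fields in the $\la$ directions.

Together with the $\nabla_i$ these operators define a connection in all the variables $t,\la,z$. It is flat. Indeed, the $\nabla_i$ and $\nabla_{\pa_k}$ all commute, $[\nabla^\eq,\nabla_i]=0$, and
$$[\nabla^\eq,\nabla_{\pa_k}]=z^{-1}L_k=-\nabla_{\pa_k},$$
in agreement with $[z\pa_z+\la\pa_\la,\pa_k]=-\pa_k$. Its restriction to $\la=0$ is $\cQ_b(X)$.

We check the hypotheses of Lemma~\ref{pull}. The operators $A_{\pa_i}=\phi_i\star$ are independent, since they send $1$ to $\phi_i$. By Proposition~\ref{iritani}c), the operator $\bS_k$ acts on $\cM/z\cM$ as quantum multiplication by an even class. On each finite dimensional quotient, $L_k$ is a polynomial in $\bS_k$. Passing to the limit, we see that $L_k$ acts on $\cM/z\cM$ as quantum multiplication by the even class $L_k(1)$. So $A_{\pa_k}$ lies in the span of the $\phi_i\star$.

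Lemma~\ref{pull} gives a retraction $\pi$ and an isomorphism $\cM\cong\pi^*\cQ_b(X)$. The parity operator and the group $W$ preserve the connection on $\cM$, the latter by Lemma~\ref{commute}. Also $W$ acts trivially at $\la=0$. By the uniqueness in Lemma~\ref{pull}, the isomorphism preserves parity, and both its matrix and the functions defining $\pi$ are $W$-invariant. This proves the first assertion.

On both sides the even quantum cohomology algebra is the span of the operators $z\nabla_{\pa_i}$ modulo $z$, because $\pi$ has invertible Jacobian in $t$. This proves the second assertion. \qed

\begin{Rem}
To first order, $\pi$ moves the big parameter by minus the logarithm of the Seidel element. We have also shown that the $z$-connection in the $\la$ directions descends to a regular one on $\ft/W$. This is the statement suggested by~\cite{BF}. Its classical counterpart is the identification of the Lie algebra of the universal centralizer with the cotangent bundle of $\ft/W$, see~\cite[2.6]{BF}.
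\end{Rem}

\subsection{Proof of Theorem~\ref{ss}a)}\label{isolated}
Replacing $T$ by a general one-parameter subgroup, we may assume that $T=\Gm$. Let $\Omega_0$ be an algebraic closure of $\Frac\C[[q,\tau]]$, and let $b_0$ be the inclusion. Expansion in $\la$ followed by $T_{b_0}$ embeds $R$ in
$$\cO_0=\Omega_0[[t,\la]].$$

Let $\Delta^T\in R$ be the discriminant of the equivariant quantum product. Its value at $q=\tau=0$ is the discriminant of $H_T^\bullet(X)$. This is nonzero, because $H_T^\bullet(X)\otimes_{\C[\la]}\C(\la)$ is a product of copies of $\C(\la)$. So $\Delta^T$ is nonzero in $\cO_0$. By Theorem~\ref{main} it is a unit times $\pi^*T_{b_0}(\Delta_X)$. Hence $\Delta_X\ne0$. \qed

\subsection{Proof of Theorems~\ref{BB} and~\ref{ss}b)}
Again we may assume that $T=\Gm$. The ring $R$ embeds in the two domains $\cO_0$ and $\cO_1$, compatibly with $\pa_i$ and $\pa_\la$. Let $\Omega$ be an algebraic closure of a residue field of the nonzero ring
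$$\Frac\cO_0\otimes_{\Frac R}\Frac\cO_1.$$
We obtain embeddings $\beta_0:\cO_0\to\Omega$ and $\beta_1:\cO_1\to\Omega$ which agree on $R$. Their Taylor homomorphisms to $\Omega[[t,\ell]]$ also agree on $R$. Hence they define the same module $\cN=H(X)\otimes\Omega[[t,\ell,z]]$, with the same operators $\nabla_i$, $\nabla^\eq$ and $\bS$.

Over $\cO_0$ we have the operator $L^0=\log_u\bS$ of~\ref{proofmain}. Over $\cO_1$ we have the operator $L^1=-z\nabla_{\pa_\la}$ of Proposition~\ref{split}. Transport them to $\cN$. For $a=0,1$ let $\cN^a$ be the module $\cN/\ell\cN$ with the connection
$$\nabla_i,\qquad\nabla^a_{z\pa_z}=\nabla^\eq+z^{-1}\la L^a.$$
The derivatives in $\ell$ cancel in the second operator, so it does act on $\cN/\ell\cN$.

Lemma~\ref{reexp} applies to $L^0$ by Lemma~\ref{log}, and to $L^1$ by Proposition~\ref{split}. So $L^0-L^1$ is a scalar on each eigenspace of the semisimple part of $\bS$ on $\cN$. These eigenspaces are submodules, and they are stable under $z\nabla_i$, $z\nabla^\eq$, $L^0$ and $L^1$. Thus $\cN^0$ is a direct sum of subconnections on each of which $\nabla^0_{z\pa_z}-\nabla^1_{z\pa_z}$ is a constant multiple of $z^{-1}$.

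It remains to identify $\cN^0$ and $\cN^1$. By~\ref{proofmain} and Proposition~\ref{split}, the connections over $\cO_0$ and $\cO_1$ are pulled back from $\cQ(X)$ and from the $\cQ(F)$ along the homomorphisms
$$\pi^*\circ T_{b_0}:\ \C[[q,\tau]]\to\cO_0,\qquad p_F^*:\ \C[[q,\tau_F-c_F]]\to\cO_1.$$
These are injective: $\pi$ is a retraction, and $(q,p_F-c_F)$ is part of a coordinate system. So
$$b=\beta_0\circ\pi^*\circ T_{b_0},\qquad b_F=\beta_1\circ p_F^*$$
are generic points.

Let $\kappa$ be one of these homomorphisms, and let $\beta$ be the corresponding $\beta_a$. For $\xi$ among the $\pa_i$ and $\pa_\la$ we have the chain rule $\xi(\kappa f)=\sum_j\xi(\kappa\tau^j)\,\kappa(\pa_jf)$. Iterating it, we find that $T_\beta\circ\kappa$ is $T_{\beta\circ\kappa}$ followed by the substitution
$$t^j\mapsto T_\beta(\kappa\tau^j)-\beta(\kappa\tau^j).$$
Now set $\ell=0$. The Jacobian of $\pi$ in $t$ is invertible over $\cO_0$, and the Jacobian of $(p_F)_F$ in $\tau$ is invertible over $\cO_1$. Hence $\cN^0$ is the pull-back of $\cQ_b(X)$ by an automorphism of $\Spf\Omega[[t]]$. Likewise $\cN^1$ is the pull-back of the sum of the $\cQ_{b_F}(F)$ by an isomorphism onto $\prod_F\Spf\Omega[[t_F]]$.

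This proves Theorem~\ref{BB}b). Part a) follows by taking the span of the operators $z\nabla_i$ at $t=z=0$. Theorem~\ref{ss}b) is immediate from a), since the points are generic. \qed

\subsection{Proof of Corollary~\ref{examples}}
By the theorems of Givental and Teleman~\cite{Gi1,T1}, the Virasoro conjecture holds for a smooth projective variety whose big quantum cohomology is generically semisimple. So only semisimplicity has to be checked.

Case a) is Theorem~\ref{ss}a). For the examples, note that $T$ has finitely many fixed points on any homogeneous space of $G$, and that a spherical variety has finitely many $G$-orbits.

For b), a rational surface is an iterated blowup of a toric surface at points. The choices of points form a connected family, which contains a toric member. So the Hilbert scheme deforms, in a smooth projective family, to the Hilbert scheme of a toric surface. There the torus has finitely many fixed points, given by monomial ideals. Generic semisimplicity is invariant under deformation by~\ref{points}. \qed

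\subsection{Proof of Theorem~\ref{flag}}
For $X=G/P$ each $q_j$ has positive degree. By the dimension axiom the equivariant structure constants and the entries of $S_k$ are homogeneous. So they lie in $\C[q,\la,z][[\tau]]$. The proof of Theorem~\ref{main} therefore applies to the homomorphism $b:\C[q][[\tau]]\to\C$ which kills $\tau$ and gives the $q_j$ the chosen nonzero values. In this case $t=\tau$.

Write $\C[\la]^W=\C[y_1,\dots,y_r]$. Let $A$ be the ring in the theorem, and let $A_G$ be the $G$-equivariant quantum cohomology over $\C[[t,y]]$. The functions $\pi^*t^i$ and $y_j$ are coordinates, so Theorem~\ref{main} gives a ring isomorphism $A_G\cong A[[y]]$. It is enough to prove that $A_G$ is regular.

The small $G$-equivariant quantum cohomology is a graded algebra, free over $\C[q]$. Its reduction modulo $q$ is the polynomial ring $H^\bullet_G(G/P)=\C[\ft]^{W_P}$. Lifting generators, we see that it is a polynomial ring over $\C[q]$. Its specialization $B$ at the chosen $q$ is thus a polynomial ring, finite over $\C[y]$.

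Now $A_G/(t)=B\otimes_{\C[y]}\C[[y]]$ is a completion of $B$, so it is regular. The $t^i$ form a regular sequence in the Jacobson radical of $A_G$, because $A_G$ is finite and free over $\C[[t,y]]$. Hence $A_G$ is regular. \qed

\end{document}
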